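\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Cy}{\mathrm{C}}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{p}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{\textbf{Asymptotic enumeration of finite groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an asymptotic formula for the number of groups of order $p^n$ as $n$ tends to infinity. Almost all of these groups turn out to have a central elementary abelian Frattini subgroup, and no automorphisms other than those which this forces. This confirms the error term proposed by Sims and answers a question of Mann. We deduce the long-standing conjecture that almost all finite groups are $2$-groups, and with it the conjecture of Pyber that almost all finite groups are nilpotent.
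\end{abstract}

\maketitle

\section{Introduction}

For a positive integer $N$, let $f(N)$ be the number of groups of order $N$. Groups are always counted up to isomorphism. Let $p$ be a prime and $G$ a finite $p$-group with Frattini subgroup $\Phi(G)$. We say that $G$ has \emph{$\Phi$-class at most $2$} if $\Phi(G)$ is central and elementary abelian. In this case every homomorphism $\theta\colon G\to\Phi(G)$ gives an automorphism $g\mapsto g\theta(g)$. These automorphisms form an elementary abelian $p$-group, and they are exactly the automorphisms acting trivially on $G/\Phi(G)$. We call $G$ \emph{rigid} if it has $\Phi$-class at most $2$ and has no further automorphisms.

Higman~\cite{Higman} bounded $f(p^n)$ from below in 1960 by counting groups of $\Phi$-class $2$. Five years later, Sims~\cite{Sims} proved an upper bound with the same leading term. His exponent has error term $O(n^{8/3})$, and he suggested that $O(n^2)$ should be the truth. The best error term known to us is due to Newman and Seeley, see~\cite[Chapter~5]{BNV}:

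\begin{theorem}[Higman-Sims-Newman-Seeley]\label{Thm:HS}
For every prime $p$,
\[
p^{\frac{2}{27}n^3-\frac49n^2}\leq f(p^n)\leq p^{\frac{2}{27}n^3+O(n^{5/2})}.
\]
\end{theorem}

Pyber~\cite{Pyber} obtained a corresponding upper bound for arbitrary orders. These results point to the powers of $2$ as the orders with the most groups. So does computation: more than $99\%$ of the groups of order at most $2000$ have order $1024$, see~\cite{BEO}. The following has become a folklore conjecture, and we refer to~\cite[Chapter~22]{BNV} for questions around it.

\begin{conjecture}\label{Conj}
Among the groups of order at most $x$, the proportion of $2$-groups tends to $1$ as $x$ tends to infinity.
\end{conjecture}

Theorem~\ref{Thm:HS} is too coarse for this, since replacing $n$ by $n-1$ changes its leading term by much less than its error term. Our first result proves Conjecture~\ref{Conj} and determines the rate of convergence.

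\begin{theorem}\label{Thm:main}
Let $x\geq2$ and $n=\lfloor\log_2x\rfloor$. Among the groups of order at most $x$, the proportion of those whose order is not $2^n$ is $2^{-\frac29n^2+O(n)}$. In particular, almost all finite groups are $2$-groups.
\end{theorem}

Pyber~\cite{Pyber} conjectured that almost all finite groups are nilpotent. A related question, associated with Erd\H{o}s and Higman (see~\cite[Chapter~22]{BNV}), is whether $f(N)\leq f(2^n)$ whenever $N\leq2^n$. Theorem~\ref{Thm:main} settles the former, and the latter for all but finitely many $n$.

\begin{corollary}\label{Cor:nilpotent}
Among the groups of order at most $x$, the proportion of nilpotent groups tends to $1$ as $x$ tends to infinity. Moreover, $\sum_{N<2^n}f(N)<f(2^n)$ for large enough $n$.
\end{corollary}

Theorem~\ref{Thm:main} rests on an asymptotic formula for $f(p^n)$. Let $\gauss{D}{z}$ denote the number of $z$-dimensional subspaces of $\F_p^D$, and let
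\begin{equation}\label{eq:A}
A(n,d)=\frac{1}{|\GL_d(p)|}\gauss{d(d+1)/2}{n-d}.
\end{equation}

\begin{theorem}\label{Thm:pgroups}
For every prime $p$ we have, with absolute implied constants,
\[
f(p^n)=\big(1+O(p^{-n^2/10})\big)\sum_{d=1}^nA(n,d)=p^{\frac{2}{27}n^3-\frac49n^2+O(n)}.
\]
Moreover, the proportion of groups of order $p^n$ that are not rigid is $O(p^{-n^2/10})$.
\end{theorem}

Thus the error term suggested by Sims is correct, and even the second term of Higman's lower bound is sharp.

Mann~\cite{Mann} asked whether most $p$-groups have a $p$-group as their automorphism group. Helleloid and Martin~\cite{HM} proved this when $p$-groups are counted by their number of generators and the length of their lower $p$-series. For counting by order, the answer is contained in Theorem~\ref{Thm:pgroups}.

\begin{corollary}\label{Cor:Mann}
Among the groups $G$ of order $p^n$, the proportion for which $\Aut(G)$ is an elementary abelian $p$-group tends to $1$ as $n$ tends to infinity.
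\end{corollary}

Our approach has a parallel in the enumeration of graphical regular representations by Xia and Zheng~\cite{XZ}, which builds on~\cite{BG,MS}. Their key step attaches to an exceptional Cayley graph a subgroup witnessing the exception. The connection set is then chosen piece by piece, in an order arranged so that a fixed proportion of the pieces are constrained by earlier ones. A similar pattern holds for the defining relations of a $p$-group $G$. In the range that matters, the failure of $G$ to have $\Phi$-class at most $2$ is witnessed by a subgroup $H$ on at most about half of the generators. Once the relations involving $H$ are chosen, each commutator of two other generators is confined to a coset of a proper subgroup of $\Phi(G)$. This gives Proposition~\ref{prop:noncentral}, the main new ingredient.

We also rely on Higman's parametrization of groups of $\Phi$-class $2$ and on the method of Sims, which is reworked in Lemmas~\ref{lem:Sims}--\ref{lem:H2} and~\ref{lem:count} so that the extremal parameters can be read off. The classification of finite simple groups enters only through a theorem of Pyber (Lemma~\ref{lem:Pyber}), and is not needed for Theorem~\ref{Thm:pgroups}.

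\section{Preliminaries}\label{Sec2}

Logarithms are to base $p$ unless indicated otherwise. Implied constants, and the meaning of ``large enough'', never depend on $p$. Maps act on the right, $[a,b]=a^{-1}b^{-1}ab$, and $\gamma_i(G)$ is the $i$th term of the lower central series of $G$. We write $H^2(G)$ for $H^2(G,\F_p)$ with trivial action.

For a finite $p$-group $G$, let $V(G)=G/\Phi(G)$, let $d(G)=\dim V(G)$, and let
\[
S(G)=\{g\in\Phi(G)\cap\Z(G):g^p=1\}.
\]
We shall use three further parameters. Let
\[
t(G)=\log|\Phi(G):S(G)|,\qquad a(G)=\log|\Phi(G):G'|,
\]
and let $s(G)$ be the least number of generators of a subgroup $H$ with $H'=G'$. Note that $G$ has $\Phi$-class at most $2$ if and only if $t(G)=0$, and that $s(G)$ does not increase on passing to quotients.

For $0\leq z\leq D$ we have the standard estimates
\begin{equation}\label{eq:gauss}
p^{z(D-z)}\leq\gauss{D}{z}\leq4p^{z(D-z)}\quad\text{and}\quad\tfrac14p^{d^2}\leq|\GL_d(p)|\leq p^{d^2}.
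\end{equation}

\begin{lemma}\label{lem:extension}
Let $H$ be a normal subgroup of a finite group $G$ such that $G/H$ is the direct product of cyclic groups $\langle Hy_i\rangle$ of orders $q_i$. Then $G$ is determined by $H$, the integers $q_i$, the automorphisms of $H$ induced by the $y_i$, and the elements $y_i^{q_i}$ and $[y_i,y_j]$ of $H$, where $i<j$.
\end{lemma}

\begin{proof}
Each element of $G$ is uniquely of the form $y_1^{e_1}y_2^{e_2}\cdots h$ with $0\leq e_i<q_i$ and $h\in H$. The listed data suffice to bring a product of two such expressions into this form.
\end{proof}

The next lemma comes from~\cite{Sims}. We include a proof for completeness.

\begin{lemma}[Sims]\label{lem:Sims}
Let $\beta\colon V\times V\to W$ be an alternating bilinear map of finite vector spaces whose values span $W$. For $U\leq V$ let $W(U)$ be the span of $\beta(U,U)$. Let $h=\dim W$, and let $s$ be the least dimension of a subspace $U$ with $W(U)=W$.
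\begin{enumerate}[\rm(a)]
\item Every $U\leq V$ satisfies $\dim W(U)\leq h-s+\dim U+1$. In particular, $s\leq h+1$.
\item If $\dim U=s$ and $W(U)=W$, then $U$ has a basis $v_1,\dots,v_s$ such that $\dim W(\langle v_1,\dots,v_j\rangle)\geq j-1$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $U_0\leq V$ with $W(U_0)\neq W$. Call a chain $U_0\leq U_1\leq\dots\leq U_k$ with $k\geq2$ \emph{good} if each term has codimension at most $1$ in the next and $W(U_1)<\dots<W(U_k)$. Good chains exist. Indeed, if $\beta(x,y)\notin W(U_0)$, then $(U_1,U_2)$ can be taken to be one of $(U_0,U_0+\langle x\rangle)$ and $(U_0+\langle x\rangle,U_0+\langle x,y\rangle)$.

Take a good chain with $k$ maximal, and suppose that $W(U_k)\neq W$. By maximality, $\beta(U_k,V)\subseteq W(U_k)$. Choose $x,y$ with $\beta(x,y)\notin W(U_k)$, and write $U_k=U_{k-1}+\langle v\rangle$. As $\beta(U_{k-1},v)\not\subseteq W(U_{k-1})$, some $v'\in\{x,x+v\}$ satisfies $\beta(U_{k-1},v')\not\subseteq W(U_{k-1})$. For $U_k'=U_{k-1}+\langle v'\rangle$ we then have
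\[
W(U_{k-1})<W(U_k')\leq W(U_k)\quad\text{and}\quad\beta(v',y)\notin W(U_k).
\]
Replacing $U_k$ by the two terms $U_k'$ and $U_k'+\langle y\rangle$ gives a longer good chain, a contradiction. Hence $W(U_k)=W$.

It follows that $s\leq\dim U_0+k$ and $h\geq\dim W(U_0)+k-1$. This gives~(a), which is trivial when $W(U)=W$. For~(b) we may assume that $W\neq0$, and apply the above with $U$ in place of $V$ and $U_0=0$. Then $U_k=U$ by the minimality of $s$, and $\dim U_j=j$ for each $j$.
\end{proof}

For a finite $p$-group $G$, the spaces $L_i(G)=\gamma_i(G)/\gamma_i(G)^p\gamma_{i+1}(G)$ form a graded Lie algebra $L(G)$ over $\F_p$, which is generated by $L_1(G)=V(G)$.

\begin{lemma}\label{lem:Lie}
Let $L=\bigoplus_{i\geq1}L_i$ be a graded Lie algebra generated by $L_1$, and let $U\leq L_1$ be such that $L_2\subseteq[U,U]+\Z(L)$. Then $L_{i+1}=[L_i,U]$ for all $i\geq2$.
\end{lemma}

\begin{proof}
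The Jacobi identity gives $[L_j,L_2]=[L_j,[U,U]]\subseteq[L_{j+1},U]$ for $j\geq1$. Taking $j=1$ settles the case $i=2$. For $i\geq3$, induction yields
\[
L_{i+1}=[[L_{i-1},U],L_1]\subseteq[L_i,U]+[L_{i-1},L_2]\subseteq[L_i,U].\qedhere
\]
\end{proof}

Suppose that the image $U$ of a subgroup $H$ in $V(G)$ satisfies $[U,U]=L_2(G)$. By Lemma~\ref{lem:Lie}, $\gamma_i(H)$ maps onto $L_i(G)$ for $i\geq2$, and so $\gamma_i(G)=\gamma_i(H)\gamma_{i+1}(G)$. Downward induction gives the well-known conclusion
\begin{equation}\label{eq:gamma}
\gamma_i(H)=\gamma_i(G)\ \text{ for all }\,i\geq2.
\end{equation}
In particular, $s(G)$ is the integer $s$ that Lemma~\ref{lem:Sims} attaches to the commutator map $V(G)\times V(G)\to L_2(G)$.

The following is a cohomological form of the count of relations in~\cite{Sims}. Bounds of a similar kind for the Schur multiplier appear in~\cite{EW}.

\begin{lemma}\label{lem:H2}
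Let $X$ be a finite $p$-group with $d(X)=d$ and $s(X)=s$. Then
\[
\dim H^2(X)\leq\binom{d+1}{2}+s\log|X'|-\sum_{j=2}^s(j-2).
\]
\end{lemma}

\begin{proof}
Write $X=F/R$ with $F$ free of rank $d$, and let $X^*=F/[R,F]R^p$ and $M=R/[R,F]R^p$. Then $M$ is a central elementary abelian subgroup of the finite $p$-group $X^*$, and $\dim H^2(X)=\dim M$ by the five-term exact sequence. Write $L_i^*=L_i(X^*)$. Intersecting $M$ with the lower central series of $X^*$ shows that
\[
\dim M\leq\sum_{i\geq1}\dim L_i^*\leq d+\binom d2+\sum_{i\geq3}\dim L_i^*.
\]

The surjection $L(X^*)\to L(X)$ is an isomorphism in degree $1$. Its kernel in degree $i$ is the image of $M\cap\gamma_i(X^*)$, and so is central. Hence, for $v\in L_1^*$, the map $w\mapsto[w,v]$ on $L_i^*$ factors through $L_i(X)$. Let $U$ and $v_1,\dots,v_s$ be as in Lemma~\ref{lem:Sims}(b) for the commutator map of $X$. Lemma~\ref{lem:Lie} gives $L_{i+1}^*=[L_i^*,U]$ for $i\geq2$, whence $\dim L_{i+1}^*\leq s\dim L_i(X)$.

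For $i=2$ we can do better. Let $E_j=[L_2^*,v_1]+\dots+[L_2^*,v_j]$, so that $E_0=0$ and $E_s=L_3^*$. By the Jacobi identity, the surjection $L_2(X)\to E_j/E_{j-1}$ induced by $w\mapsto[w,v_j]$ kills $[v_k,v_l]$ whenever $k,l<j$. For $j\geq2$ its kernel therefore has dimension at least $j-2$. Thus $\dim L_3^*\leq s\dim L_2(X)-\sum_{j=2}^s(j-2)$. Since $\sum_{i\geq2}\dim L_i(X)\leq\log|X'|$, the lemma follows.
\end{proof}

We next recall how central extensions are parametrized. Let $G$ be a finite $p$-group with $|S(G)|=p^z$, and identify $G/S(G)$ with a group $X$. As $S(G)\leq\Phi(G)$, the transgression $\Hom(S(G),\F_p)\to H^2(X)$ is injective. Denote its $z$-dimensional image by $\Sigma(G)$. The following facts are standard, and~(c) is the parametrization used by Higman~\cite{Higman}.

\begin{lemma}\label{lem:Sigma}
With the above notation, the following hold.
\begin{enumerate}[\rm(a)]
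\item The group $G$ is determined by $X$ and the $\Aut(X)$-orbit of $\Sigma(G)$.
\item An automorphism of $G$ induces an automorphism of $X$ stabilizing $\Sigma(G)$, and the transgression is equivariant.
\item The groups $G$ of order $p^n$ with $d(G)=d$ and $t(G)=0$ correspond bijectively, through $\Sigma(G)$, to the orbits of $\GL_d(p)$ on the $(n-d)$-dimensional subspaces of the $\binom{d+1}{2}$-dimensional space $H^2(\Cy_p^d)$.
\end{enumerate}
\end{lemma}

Finally, we need the main theorem of~\cite{Pyber}.

\begin{lemma}[Pyber]\label{lem:Pyber}
There is an absolute constant $c$ such that the number of groups of order $N$ whose Sylow subgroups have prescribed isomorphism types is at most $N^{c\mu}$, where $\mu$ is the largest exponent in the prime factorization of $N$.
\end{lemma}

\section{Constrained relations}\label{Sec3}

A group of $\Phi$-class at most $2$ on $d$ generators is described by $\binom{d+1}{2}$ commutators and $p$th powers, which may be chosen freely in the Frattini subgroup. The two subsections below measure how much of this freedom is lost when $t(G)>0$, and when there is an additional automorphism.

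\subsection{Constraints from the Frattini subgroup}

The aim here is the following bound. Its last term is the saving on which the whole paper depends.

\begin{proposition}\label{prop:noncentral}
Let $d,s,a,t$ be nonnegative integers such that $u:=s+a+t\leq d$, and let $m=n-d$. The number of groups $G$ of order $p^n$ with $d(G)=d$, $s(G)=s$, $a(G)=a$ and $t(G)=t$ is at most
\[
p^{m\binom{d+1}{2}+mst-t\binom{d-u}{2}}.
\]
\end{proposition}

Two lemmas are needed. The first finds the witnessing subgroup, and the second gives the constraint that it imposes.

\begin{lemma}\label{lem:witness}
Each group $G$ as in Proposition~$\ref{prop:noncentral}$ has a subgroup $H$ such that
\[
d(H)=u,\quad s(H)\leq s,\quad\Phi(H)=\Phi(G)\quad\text{and}\quad\Z(H)\cap\Phi(H)=\Z(G)\cap\Phi(G).
\]
In particular, $S(H)=S(G)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:gamma}, there are generators $x_1,\dots,x_d$ of $G$ with $\langle x_1,\dots,x_s\rangle'=G'$. The group $\Phi(G)/G'$ of order $p^a$ is generated by the images of the $x_i^p$, and hence by at most $a$ of them. The intersection of the subgroups $\C_{\Phi(G)}(x_i)$ is $\Z(G)\cap\Phi(G)$. Its index in $\Phi(G)$ is at most $p^t$, so it is already the intersection of at most $t$ of these subgroups.

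Let $H$ be generated by $u$ of the $x_i$, including $x_1,\dots,x_s$ and those just selected. Then $H$ contains $\Phi(G)$ with index $p^u$, which gives $d(H)=u$ and $\Phi(H)=\Phi(G)$. The other assertions hold by construction.
\end{proof}

\begin{lemma}\label{lem:coset}
Let $H$ be a finite $p$-group, let $b\in H$, and let $\alpha$ and $\beta$ be automorphisms of $H$ such that $\beta$ fixes $\Z(H)\cap\Phi(H)$ pointwise. The elements $c\in\Phi(H)$ that induce the automorphism $[\alpha,\beta]$ of $H$ and satisfy
\begin{equation}\label{eq:norm}
c\,c^{\beta}\cdots c^{\beta^{p-1}}=(b^{-1})^\alpha b
\end{equation}
lie in a single coset of $S(H)$.
\end{lemma}

\begin{proof}
Let $c$ and $cw$ be two such elements. They induce the same automorphism of $H$, so $w\in\Z(H)\cap\Phi(H)$. Replacing $c$ by $cw$ therefore multiplies the left-hand side of~\eqref{eq:norm} by $w^p$. Hence $w^p=1$, and $w\in S(H)$.
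\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:noncentral}$]
Let $G$ be one of the groups to be counted, and let $H$ be as in Lemma~\ref{lem:witness}. Then $H$ is normal in $G$ and $G/H$ is elementary abelian of rank $d-u$. Let $y_1,\dots,y_{d-u}$ be lifts of a basis of $G/H$. We choose the data of Lemma~\ref{lem:extension} in three steps.

First we choose $H$. There is a sequence of quotients
\[
H_0=H/\Phi(H)\cong\Cy_p^u,\quad H_1,\quad\dots,\quad H_t=H/S(H),
\]
in which each term is a central extension of the previous one by $\Cy_p$. Moreover, $H$ is a central extension of $H_t$ by $\Cy_p^{m-t}$. For each $j$ we have $d(H_j)=u$, $s(H_j)\leq s$ and $|H_j'|\leq p^t$, and so $\dim H^2(H_j)\leq\binom{u+1}{2}+st$ by Lemma~\ref{lem:H2}. The number of choices for $H$ is thus at most
\begin{equation}\label{eq:step1}
p^{m\binom{u+1}{2}+mst}.
\end{equation}

Next we choose, for each $i$, the automorphism $\alpha_i$ of $H$ induced by $y_i$ and the element $b_i=y_i^p$ of $\Phi(H)$. Since $\alpha_i$ is trivial on $H/\Phi(H)$, it multiplies each of $u$ fixed generators of $H$ by an element of $\Phi(H)$. The number of choices in this step is therefore at most
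\begin{equation}\label{eq:step2}
p^{m(u+1)(d-u)}.
\end{equation}
By Lemma~\ref{lem:witness}, we need only keep those choices for which every $\alpha_i$ fixes $\Z(H)\cap\Phi(H)$ pointwise.

Finally we choose $c=[y_i,y_j]\in\Phi(H)$ for each $i<j$. This element induces $[\alpha_i,\alpha_j]$ on $H$, and
\[
c\,c^{y_j}\cdots c^{y_j^{p-1}}=[y_i,y_j^p]=(b_j^{-1})^{\alpha_i}b_j.
\]
By Lemma~\ref{lem:coset}, the earlier choices leave at most $|S(H)|=p^{m-t}$ possibilities for $c$. The number of choices in this step is at most
\begin{equation}\label{eq:step3}
p^{(m-t)\binom{d-u}{2}}.
\end{equation}

As $\binom{u+1}{2}+(u+1)(d-u)+\binom{d-u}{2}=\binom{d+1}{2}$, the product of~\eqref{eq:step1}, \eqref{eq:step2} and~\eqref{eq:step3} is the stated bound.
\end{proof}

\subsection{Constraints from an automorphism}

For an invertible linear map $g$ of a finite vector space over $\F_p$, let
\[
r(g)=\min_{\lambda\in\F_p}\rank(g-\lambda).
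\]
Let $\rho(g)$ be the corresponding minimum over all $\lambda$ in the algebraic closure $\overline{\F}_p$. For an automorphism $g$ of a finite $p$-group $X$, let $\overline{g}$ be the map induced on $V(X)$, and let $\Fix_z(g)$ be the number of $g$-invariant $z$-dimensional subspaces of $H^2(X)$.

\begin{proposition}\label{prop:fix}
Let $X$ be a finite $p$-group with $d(X)=d\geq3$, $|\Phi(X)|=p^t$ and $\dim H^2(X)=D$, and let $g\in\Aut(X)$.
\begin{enumerate}[\rm(a)]
\item If $\overline{g}\neq1$, then $\Fix_z(g)\leq p^{z(D+t-(d-2))}$.
\item If $k\geq1$ and $r(\overline{g})>4(k-1)$, then $\Fix_z(g)\leq p^{z(D+t-k(d-2k))}$.
\end{enumerate}
\end{proposition}

This will follow from two lemmas of linear algebra.

\begin{lemma}\label{lem:invariant}
An invertible linear map $g$ of $\F_p^D$ has at most $p^{z(D-\rho(g))}$ invariant subspaces of dimension $z$.
\end{lemma}

\begin{proof}
Fix $h\in\GL_z(p)$, and consider the linear maps $\iota\colon\F_p^z\to\F_p^D$ with $\iota g=h\iota$. Over $\overline{\F}_p$, take a basis in which $h$ is triangular. The images of the basis vectors under $\iota$ can then be chosen in turn, each from a coset of some $\ker(g-\lambda)$. So the maps $\iota$ form a space of dimension at most $z(D-\rho(g))$, and there are at most $|\GL_z(p)|\,p^{z(D-\rho(g))}$ pairs $(h,\iota)$. Each invariant $z$-dimensional subspace is the image of $\iota$ for exactly $|\GL_z(p)|$ of these pairs.
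\end{proof}

\begin{lemma}\label{lem:wedge}
Let $V=\F_p^d$, $g\in\GL(V)$ and $k\geq1$. If $r(g)>4(k-1)$, then $\rho(\Lambda^2g)\geq k(d-2k)$.
\end{lemma}

\begin{proof}
Let $U$ be maximal among the subspaces with $U\cap Ug=0$, and write $V=U\oplus Ug\oplus Y$. By maximality, $yg\in U+Ug+\langle y\rangle$ for every $y\in Y$. Hence $g$ followed by the projection onto $Y$ acts on $Y$ as a scalar $\lambda$. This gives $Y(g-\lambda)\leq U+Ug$, and so $r(g)\leq4\dim U$. Thus $\dim U\geq k$.

Replacing $U$ by a subspace and enlarging $Y$, we may assume that $V=U\oplus Ug\oplus Y$ with $\dim U=k$. Let $\pi$ be the associated projection of $\Lambda^2V$ onto $Ug\wedge Y$, a space of dimension $k(d-2k)$. For $v\in U$ and $y\in Y$, the vector $\omega=v\wedge yg^{-1}$ satisfies $\omega\pi=0$ and $\omega(\Lambda^2g)=vg\wedge y$. So $\Lambda^2g-\lambda$ followed by $\pi$ is surjective for every $\lambda\in\overline{\F}_p$.
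\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:fix}$]
Let $V=V(X)$. The universal coefficient theorem gives an exact sequence of $\GL(V)$-modules
\begin{equation}\label{eq:H2V}
0\to V^*\to H^2(V)\to\Lambda^2V^*\to0.
\end{equation}
Note that $\rho$ does not increase on passing to a submodule or quotient, and that $r$ is unchanged on passing to the dual. Let $\rho_0$ be the value of $\rho$ for the action of $\overline{g}$ on $H^2(V)$.

In case~(b), Lemma~\ref{lem:wedge} gives $\rho_0\geq k(d-2k)$. In particular, $\rho_0\geq d-2$ if $\overline{g}$ is not scalar. If $\overline{g}$ is a scalar $\lambda\neq1$, then it acts on $V^*$ and $\Lambda^2V^*$ as the distinct scalars $\lambda^{-1}$ and $\lambda^{-2}$, and again $\rho_0\geq d-2$.

The kernel of the inflation $H^2(V)\to H^2(X)$ is the image of $\Hom(\Phi(X),\F_p)^X$, so it has dimension at most $t$. The value of $\rho$ for the action of $g$ on $H^2(X)$ is therefore at least $\rho_0-t$. Now apply Lemma~\ref{lem:invariant}.
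\end{proof}

\section{Reduction}\label{Sec4}

Let $\mathcal{Z}$ be the set of groups of order $p^n$. Call an integer $d$ \emph{admissible} if $|d-2n/3|\leq n/100$. For a nonnegative integer $\tau$, let
\begin{align*}
\mathcal{Y}&=\{G\in\mathcal{Z}:d(G)\text{ is admissible},\ s(G)\leq n/100,\ a(G)\leq n/100\},\\
\mathcal{T}_\tau&=\{G\in\mathcal{Z}:d(G)\text{ is admissible},\ t(G)\leq\tau\}.
\end{align*}
We show in this section that, for a suitable constant $\tau$, very few groups lie outside $\mathcal{T}_\tau$. The first lemma is essentially the count made by Sims~\cite{Sims}.

\begin{lemma}\label{lem:count}
The number of $G\in\mathcal{Z}$ with $d(G)=d$, $s(G)=s$ and $|G'|=p^\ell$ is at most
\[
p^{\frac12(\ell-s)(d^2+s\ell)+O(n^{8/3})}.
\]
\end{lemma}

\begin{proof}
Let $N=(G')^p\gamma_3(G)$ and $W=G'/N$. We may fix $h=\dim W$. Take $U\leq V(G)$ of dimension $s$ with $[U,U]=W$, and let $H$ be generated by lifts of a basis of $U$. By~\eqref{eq:gamma} we have $H'=G'$ and $L_2(H)=W$. The abelian groups $H/H'$ and $G/H$ have ranks $s$ and $d-s$. Let $x_1,\dots,x_s$ and $y_1,\dots,y_{d-s}$ be lifts of generators of their respective cyclic direct factors. Together, these elements map to a basis of $V(G)$. Fix also a basis of $W$.

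First we choose the commutator map $\beta\colon V(G)\times V(G)\to W$ in these bases. Split the basis of $V(G)$ into $O(n^{1/3})$ blocks of size $O(n^{2/3})$. By Lemma~\ref{lem:Sims}(a), the values of $\beta$ on the union of any two blocks span a subspace of dimension at most $h-s+O(n^{2/3})$. As $W$ has at most $p^{n^2}$ subspaces, there are $p^{O(n^{8/3})}$ ways to choose all these spans. Hence the number of choices for $\beta$ is at most
\begin{equation}\label{eq:beta}
p^{\frac12d^2(h-s)+O(n^{8/3})}.
\end{equation}

Next we choose $H$, together with its map onto $H_0=H/N$. Applying Lemma~\ref{lem:extension} to the central subgroup $W$ of $H_0$, we see that $\beta$ leaves $p^{O(n^2)}$ choices for $H_0$ and the images of the $x_i$ in it. There are quotients $H_0,H_1,\dots,H_{\ell-h}=H$ of $H$, each a central extension of the previous one by $\Cy_p$. All of them have the same commutator map $U\times U\to W$, so the minimality of $U$ gives $d(H_j)=s(H_j)=s$. Since $|H_j'|=p^{h+j}$, Lemma~\ref{lem:H2} yields $\dim H^2(H_j)\leq s(h+j)+O(n)$. The number of choices for $H$ and its elements $x_1,\dots,x_s$ is thus at most
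\begin{equation}\label{eq:H}
p^{\frac12s(\ell^2-h^2)+O(n^2)}.
\end{equation}

Finally we apply Lemma~\ref{lem:extension} to the subgroup $H$ of $G$. There are $p^{O(n^2)}$ choices for the integers $q_j$ and the elements $y_j^{q_j}$. The remaining data are determined by the $\binom d2-\binom s2$ commutators $[x_i,y_j]$ and $[y_i,y_j]$, each of which is already known modulo $N$. The number of choices in this step is at most
\begin{equation}\label{eq:rest}
p^{\frac12(d^2-s^2)(\ell-h)+O(n^2)}.
\end{equation}

The main terms of the exponents in~\eqref{eq:beta}, \eqref{eq:H} and~\eqref{eq:rest} add up to
\[
\tfrac12(\ell-s)(d^2+s\ell)-\tfrac12sh(h-s),
\]
and $h-s\geq-1$ by Lemma~\ref{lem:Sims}(a).
\end{proof}

\begin{lemma}\label{lem:ZtoY}
There is an absolute constant $\delta>0$ such that $|\mathcal{Z}\setminus\mathcal{Y}|\leq p^{(\frac{2}{27}-\delta)n^3}$ for large enough $n$.
\end{lemma}

\begin{proof}
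Consider $\varphi(d,s,\ell)=(\ell-s)(d^2+s\ell)$ on the compact set of real triples with $0\leq s\leq d$, $\ell\geq0$ and $d+\ell\leq1$. We claim that its maximum is $4/27$, and that this is attained only at $(2/3,0,1/3)$.

At a maximum we have $\ell>s$. Then $\varphi$ is strictly increasing in $d$, and so $d+\ell=1$. If $\ell\leq d$, then
\[
\varphi=\ell d^2-s(d^2-\ell^2+s\ell)\leq\ell d^2\leq\tfrac4{27},
\]
with equality throughout only for $s=0$ and $\ell=1/3$. If $\ell>d$, then
\[
(\ell-s)+2(d^2+s\ell)=\ell+2d^2+s(\ell-d)\leq\ell+2d^2+d(\ell-d)=1,
\]
and so $\varphi\leq1/8<4/27$. This proves the claim.

For $G\in\mathcal{Z}\setminus\mathcal{Y}$, the triple $(d(G),s(G),\log|G'|)/n$ is bounded away from $(2/3,0,1/3)$, since $a(G)=n-d(G)-\log|G'|$. There are at most $(n+1)^3$ such triples, so the result follows from Lemma~\ref{lem:count} and compactness.
\end{proof}

We can now bring in Proposition~\ref{prop:noncentral}. Observe that, for $0\leq d\leq n$,
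\begin{equation}\label{eq:free}
(n-d)\binom{d+1}{2}\leq\frac{2}{27}n^3+\frac18n^2.
\end{equation}

\begin{proposition}\label{prop:ZtoT}
Let $C$ be a positive integer, and let $\tau=30(C+1)$. For $n$ large enough in terms of $C$, we have $|\mathcal{Z}\setminus\mathcal{T}_\tau|\leq p^{\frac{2}{27}n^3-Cn^2}$.
\end{proposition}

\begin{proof}
Let $G\in\mathcal{Y}\setminus\mathcal{T}_\tau$ have parameters $d,s,a,t$, and let $m=n-d$ and $u=s+a+t$. Then $\tau<t\leq m\leq n/3+n/100$, and so $d-u\geq n/3-4n/100>0.29n$. For large enough $n$ this gives
\[
\binom{d-u}{2}-ms\geq0.04n^2-0.004n^2>\frac{n^2}{30}.
\]
Summing the bound of Proposition~\ref{prop:noncentral} over all parameters and using~\eqref{eq:free}, we get
\[
|\mathcal{Y}\setminus\mathcal{T}_\tau|\leq(n+1)^4\,p^{\frac{2}{27}n^3+\frac18n^2-(C+1)n^2}.
\]
Adding the bound of Lemma~\ref{lem:ZtoY} proves the proposition.
\end{proof}

\section{Estimate $|\mathcal{T}_\tau|$}\label{Sec5}

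Fix $\tau$. In this section, implied constants and the meaning of ``large enough'' may depend on $\tau$. For admissible $d$ and $0\leq t\leq\tau$, let
\[
\mathcal{T}(d,t)=\{G\in\mathcal{Z}:d(G)=d,\ t(G)=t\}.
\]
These sets partition $\mathcal{T}_\tau$. For $G\in\mathcal{T}(d,t)$ we write
\[
X=G/S(G),\qquad D=\dim H^2(X),\qquad z=n-d-t.
\]
Then $d(X)=d$, $|\Phi(X)|=p^t$ and $\dim\Sigma(G)=z$. Lemma~\ref{lem:Sims}(a) gives $s(X)\leq t+1$. Using Lemma~\ref{lem:H2} for the upper bound, and inflation from $V(X)$ for the lower bound, we have
\begin{equation}\label{eq:D}
\binom{d+1}{2}-t\leq D\leq\binom{d+1}{2}+t(t+1).
\end{equation}
Since $d$ is admissible, the following inequalities hold for large enough $n$:
\begin{equation}\label{eq:numerics}
z(d-z)\geq0.105n^2,\quad z(4d-z)-d^2\geq0.25n^2,\quad\min\{zd,\,d^2/2\}\geq0.21n^2.
\end{equation}

\begin{lemma}\label{lem:structure}
For $G\in\mathcal{T}(d,t)$, we have $X\cong K\times\Cy_p^e$ with $|K|=p^{O(1)}$. In particular, $e=d-O(1)$, and there are $p^{O(1)}$ possibilities for $X$.
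\end{lemma}

\begin{proof}
The group $\Phi(X)$ is generated by at most $t$ commutators and $p$th powers. So $G$ has a subgroup $H$ on at most $2t$ generators with $\Phi(G)=\Phi(H)S(G)$. Let $B$ be the preimage in $G$ of the centralizer in $X$ of the image of $H$. Every conjugacy class of $X$ has size at most $|X'|\leq p^t$, and hence $|G:B|\leq p^{2t^2}$.

For $b\in B$, the map $h\mapsto[h,b]$ is a homomorphism from $H$ to $S(G)$, and so it kills $\Phi(H)$. Thus $B$ centralizes $\Phi(G)$. The three subgroups lemma now gives $B'\leq\Z(G)$, and then $[b_1,b_2]^p=[b_1,b_2^p]=1$ for all $b_1,b_2\in B$. Therefore $B'\leq S(G)$, and the image of $B$ in $X$ is abelian.

As $X$ is generated by this image and at most $2t^2$ further elements, we obtain $|X:\Z(X)|\leq p^{2t^2+2t^3}$. The $p$th power map on $\Z(X)$ has image in $\Phi(X)$, so its kernel $\Omega$ has index at most $p^t$ in $\Z(X)$. Let $E$ be a complement to $\Omega\cap\Phi(X)$ in $\Omega$. Then $E$ is central and elementary abelian, $E\cap\Phi(X)=1$, and $|X:E|=p^{O(1)}$. If $K$ is the preimage in $X$ of a complement to the image of $E$ in $V(X)$, then $X=K\times E$.
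\end{proof}

\begin{lemma}\label{lem:Burnside}
Let $X$ be as above, and let $\Gamma\leq\Aut(X)$ act faithfully on $V(X)$. For large enough $n$,
\[
\sum_{1\neq g\in\Gamma}\Fix_z(g)\leq p^{-n^2/10}\gauss{D}{z}.
\]
\end{lemma}

\begin{proof}
At most $p^{24d+1}$ elements $g$ of $\Gamma$ have $r(\overline{g})\leq12$, and to the non-identity ones we apply Proposition~\ref{prop:fix}(a). To the remaining elements, of which there are at most $p^{d^2}$, we apply Proposition~\ref{prop:fix}(b) with $k=4$. By~\eqref{eq:gauss}, the sum divided by $\gauss{D}{z}$ is at most
\[
p^{-z(d-z)+O(n)}+p^{d^2-z(4d-z)+O(n)}.
\]
The lemma now follows from~\eqref{eq:numerics}.
\end{proof}

Recall the numbers $A(n,d)$ defined in~\eqref{eq:A}.

\begin{proposition}\label{prop:T}
For large enough $n$ and admissible $d$, the following hold.
\begin{enumerate}[\rm(a)]
\item $A(n,d)\leq|\mathcal{T}(d,0)|\leq(1+p^{-n^2/10})A(n,d)$.
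\item At most $2p^{-n^2/10}A(n,d)$ groups in $\mathcal{T}(d,0)$ are not rigid.
\item $|\mathcal{T}(d,t)|\leq p^{-n^2/5}A(n,d)$ for $1\leq t\leq\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $t=0$, so that $X=\Cy_p^d$, and take $\Gamma=\GL_d(p)$. Part~(a) follows from Lemmas~\ref{lem:Sigma}(c) and~\ref{lem:Burnside} and the orbit-counting lemma. An orbit with stabilizers of order $w$ contributes $1$ to $|\mathcal{T}(d,0)|$ and $1/w$ to $A(n,d)$. So, by~(a), at most $2p^{-n^2/10}A(n,d)$ orbits have nontrivial stabilizers. If $\Sigma(G)$ has trivial stabilizer, then Lemma~\ref{lem:Sigma}(b) shows that $\Aut(G)$ acts trivially on $V(G)$, that is, $G$ is rigid. This proves~(b).

Now let $t\geq1$. Fix one of the $p^{O(1)}$ groups $X=K\times\Cy_p^e$ allowed by Lemma~\ref{lem:structure}, and let $\Gamma=\GL_e(p)$ act on the second factor. By Lemmas~\ref{lem:Sigma}(a) and~\ref{lem:Burnside}, at most $2\gauss{D}{z}/|\GL_e(p)|$ groups in $\mathcal{T}(d,t)$ give rise to this $X$. Writing $m=n-d$ and using~\eqref{eq:gauss} and~\eqref{eq:D}, we obtain
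\[
|\mathcal{T}(d,t)|\leq p^{(m-t)\binom{d+1}{2}-m^2-d^2+O(n)}\leq p^{-t\binom{d+1}{2}+O(n)}A(n,d).
\]
In view of~\eqref{eq:numerics}, this gives~(c).
\end{proof}

For Theorem~\ref{Thm:main} we also need a weaker form of rigidity, which fails for a far smaller number of groups.

\begin{proposition}\label{prop:coprime}
For each positive integer $C$ there is a constant $\kappa$ with the following property. For large enough $n$, at most $2^{\frac{2}{27}n^3-Cn^2+1}$ groups $G$ of order $2^n$ have an automorphism $\alpha$ of odd order with $|G:\C_G(\alpha)|>\kappa$.
\end{proposition}

\begin{proof}
Take $p=2$, $\tau=30(C+1)$, $k=5(C+2)$ and $\kappa=2^{5k+\tau}$. By Proposition~\ref{prop:ZtoT}, it suffices to show that at most $2^{\frac{2}{27}n^3-Cn^2}$ groups $G\in\mathcal{T}_\tau$ have such an automorphism $\alpha$.

Fix $d$, $t$, $X$ and the automorphism $g$ of $X$ induced by $\alpha$. By Lemma~\ref{lem:structure}, there are at most $2^{n^2+O(n)}$ choices for these. We bound the number of possibilities for the $g$-invariant subspace $\Sigma(G)$. Since $\alpha$ has odd order, $|G:\C_G(\alpha)|$ is the product of the corresponding indices for the three factors $V(G)$, $\Phi(G)/S(G)$ and $S(G)$. Hence one of the following cases occurs.

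Case 1: $\rank(\overline{g}-1)>4k$.

As $p=2$, we have $r(\overline{g})>4k$. By Proposition~\ref{prop:fix}(b) and~\eqref{eq:numerics}, the number of possibilities for $\Sigma(G)$ is at most $2^{zD-kzd+O(n)}\leq2^{zD-kn^2/5}$.

Case 2: $\rank(\overline{g}-1)\leq4k$ and $|S(G):\C_{S(G)}(\alpha)|\geq2^k$.

By~\eqref{eq:H2V}, the rank of $g-1$ on $H^2(V(X))$ is $O(n)$. By~\eqref{eq:D}, the image of $H^2(V(X))$ has codimension $O(1)$ in $H^2(X)$. Hence the image $Y$ of $g-1$ on $H^2(X)$ has dimension $O(n)$. Lemma~\ref{lem:Sigma}(b) shows that $\Sigma(G)$ has a basis with at least $k$ members in $Y$. So the number of possibilities for $\Sigma(G)$ is at most $|Y|^k2^{(z-k)D}\leq2^{zD-kn^2/5}$.

Finally, $zD\leq\frac{2}{27}n^3+\frac18n^2+O(n)$ by~\eqref{eq:free} and~\eqref{eq:D}. For large enough $n$, the total number of groups is thus at most $2^{\frac{2}{27}n^3+2n^2-kn^2/5}=2^{\frac{2}{27}n^3-Cn^2}$.
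\end{proof}

\section{Proof of main results}

We treat $p$-groups first, and then pass to arbitrary orders.

\begin{proof}[Proof of Theorem~$\ref{Thm:pgroups}$]
Let $A(n)=\sum_{d=1}^nA(n,d)$, and write $d=2n/3+\xi$. Whenever $A(n,d)\neq0$, the estimates~\eqref{eq:gauss} give
\begin{align*}
\log A(n,d)&=(n-d)\binom{d+1}{2}-(n-d)^2-d^2+O(1)\\
&=\frac{2}{27}n^3-\frac49n^2-\frac56n\xi-\frac12(n+\xi+5)\xi^2+O(1).
\end{align*}
Since $n+\xi\geq n/3$, it follows that
\begin{equation}\label{eq:An}
A(n)=p^{\frac{2}{27}n^3-\frac49n^2+O(n)},
\end{equation}
and that the terms with $d$ not admissible contribute $O(p^{-n^2})A(n)$.

Take $C=1$ and $\tau=60$. By Proposition~\ref{prop:ZtoT} and~\eqref{eq:An}, we have $|\mathcal{Z}\setminus\mathcal{T}_\tau|=O(p^{-n^2/2})A(n)$. By Proposition~\ref{prop:T}(c), the groups $G\in\mathcal{T}_\tau$ with $t(G)\geq1$ number $O(p^{-n^2/5})A(n)$. By Proposition~\ref{prop:T}(a), those with $t(G)=0$ number $(1+O(p^{-n^2/10}))A(n)$. By Proposition~\ref{prop:T}(b), only $O(p^{-n^2/10})A(n)$ of the latter are not rigid. Both assertions follow.
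\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:main}$]
Let $E$ be the number of groups of order at most $x$ whose order is not $2^n$. Clearly $E\geq f(2^{n-1})$, and Theorem~\ref{Thm:pgroups} gives
\begin{equation}\label{eq:ratio}
f(2^{n-1})=2^{\frac{2}{27}n^3-\frac23n^2+O(n)}=2^{-\frac29n^2+O(n)}f(2^n).
\end{equation}
So it suffices to prove that $E\leq2^{O(n)}f(2^{n-1})$ for large enough $n$. By~\eqref{eq:ratio}, we may discard any family of $O(2^{\frac{2}{27}n^3-n^2})$ groups.

A group counted by $E$ has order $2^kr<2^{n+1}$, where $r$ is odd and $k\leq n-1$. Let $j=n+1-k$, so that $r<2^j$.

We first discard the groups with $j$ large. Counting power-commutator presentations gives $f(q^e)\leq q^{e^3/6}$ for every prime $q$, see~\cite{Higman}. For odd $q$ this is at most $2^{(\log_2q^e)^3/15}$, because $6(\log_23)^2>15$. So there are at most $2^{j^3/15}$ choices for the Sylow subgroups of odd order of a group of order $2^kr$. By Theorem~\ref{Thm:pgroups} and Lemma~\ref{lem:Pyber},
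\[
\log_2f(2^kr)\leq\frac{2}{27}k^3+\frac{1}{15}j^3+O(n^2).
\]
Now $(n+1)^3-k^3\geq\max\{j^3,jn^2\}$ and $\frac{2}{27}-\frac1{15}=\frac1{135}$, whence
\[
\log_2f(2^kr)\leq\frac{2}{27}n^3-\frac{jn^2}{135}+O(n^2).
\]
There are fewer than $2^{n+1}$ orders to consider. Hence there is an absolute constant $J$ such that all groups with $j>J$ may be discarded. From now on, ``bounded'' means bounded in terms of $J$, and so $r$ is bounded.

Let $G$ be one of the remaining groups, let $P$ be a Sylow $2$-subgroup of $G$, and let $Q$ be the core of $P$ in $G$. Then $|G:Q|\leq r!$ is bounded, and $\log_2|Q|=n-O(1)$. Given $Q$, the group $G$ is determined by $G/Q$, the automorphisms of $Q$ induced by a transversal, and the corresponding factor set. As $|\Aut(Q)|\leq2^{n^2}$, each $Q$ arises from at most $2^{c_1n^2}$ groups $G$, where $c_1$ is an absolute constant. Apply Proposition~\ref{prop:coprime} to $Q$, with a fixed integer $C\geq c_1+2$. It allows us to discard every $G$ having an element $g$ of odd order with $|Q:\C_Q(g)|>\kappa$. In the groups that are left, every element of odd order has a bounded number of conjugates.

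For such a group $G$, choose one Sylow subgroup for each prime dividing $r$, and let $\Delta$ be the union of all their conjugates. Then $\Delta$ is a normal subset of bounded size, consisting of elements of order at most $r$. Let $R=\langle\Delta\rangle$. We bound $|R|$ by the argument of Dietzmann's lemma. In a product of elements of $\Delta$, equal factors can be brought together at the cost of replacing the other factors by conjugates. So every element of $R$ is a product of fewer than $r|\Delta|$ elements of $\Delta$, and $|R|$ is bounded.

As $G/R$ is a $2$-group, we have $G=RP$. Thus $G$ is the quotient of a semidirect product $R\rtimes P$ by a normal subgroup of bounded order $|R\cap P|$. There are boundedly many choices for $R$ and $k$, and $f(2^k)\leq f(2^{n-1})$ choices for $P$. There are at most $|\Aut(R)|^n=2^{O(n)}$ choices for the action of $P$ on $R$, and $2^{O(n)}$ choices for the normal subgroup. Therefore $E\leq2^{O(n)}f(2^{n-1})$, as required.
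\end{proof}

\begin{proof}[Proof of Corollaries~$\ref{Cor:nilpotent}$ and~$\ref{Cor:Mann}$]
Finite $2$-groups are nilpotent, so the first assertion of Corollary~\ref{Cor:nilpotent} follows from Theorem~\ref{Thm:main}. The second is obtained by taking $x=2^n$ there. The automorphism group of a rigid group $G$ is isomorphic to $\Hom(V(G),\Phi(G))$, so Corollary~\ref{Cor:Mann} follows from Theorem~\ref{Thm:pgroups}.
\end{proof}

\end{document}
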